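# Every planar set of measure 100 contains the vertices of a triangle of area 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős asked in 1978 whether there is an absolute constant $C$ such that every measurable planar set of measure greater than $C$ contains the vertices of a triangle of area exactly 1. We prove that there is, and that $C=100$ suffices. The best previous bound for a subset of $[0,R]^2$ with no such triangle was $O\big(R^2(\log\log R/\log R)^{1/2}\big)$. We also show that the pairs $(x,y)\in A\times A$ that do not extend to a unit-area triangle in $A$ have measure $O(|A|)$, which is the optimal order, and we deduce the analogue of the main theorem for simplices in every dimension. The proof is a scale-invariant form of the high-low method for incidence lower bounds, which Cohen, Pohoata and Zakharov used for Heilbronn's triangle problem.

## 1. Introduction

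Write $|A|$ for Lebesgue measure. Erdős observed that a measurable planar set of infinite measure contains the vertices of a triangle of area 1. He then asked the following [5, pp. 122–123], [6, p. 323].

> Is there an absolute constant $C$ such that every measurable $A\subset\mathbb R^2$ with $|A|>C$ contains the vertices of a triangle of area 1?

This is Problem G13 in Croft, Falconer and Guy [4] and Problem 352 in Bloom's list [1]. An open disc shows that $C\ge 4\pi/\sqrt{27}$, and Erdős suspected that this is the right value.

### Previous results

Freiling and Mauldin (see [10, 11]) showed that measure greater than $4\pi/\sqrt{27}$ forces a triangle of area *greater than* 1. They also answered the question for unions of the interiors of at most three compact convex sets. Kovač and Predojević [9] treat related questions for sets of infinite measure.

For general sets of finite measure, the known bounds grow with the diameter. Let $M(R)$ be the supremum of $|A|$ over measurable $A\subset[0,R]^2$ that span no triangle of area 1. An argument indicated by Graham [7], and worked out in [2], gives $M(R)=o(R^2)$. The best bound we know of was proved in 2026 by Bulj and Kovač [2, Theorem 2]:
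$$
M(R)=O\left(R^2\Big(\frac{\log\log R}{\log R}\Big)^{1/2}\right).
$$

### New results

We prove that $M(R)\le 100$ for every $R$, which answers Erdős's question.

**Theorem 1.** *Let $a>0$. Every measurable set $A\subset\mathbb R^2$ with $|A|\ge 100a$ contains the vertices of a triangle of area exactly $a$.*

We do not determine the optimal constant. It lies between $4\pi/\sqrt{27}$ and 100.

For distinct $x,y\in\mathbb R^2$ and $a\ge0$, define the line
$$
\ell_a(x,y)=\{z\in\mathbb R^2:\tfrac12\det(y-x,z-x)=a\}.
$$
Thus $\ell_0(x,y)$ is the line through $x$ and $y$, and $\ell_a(x,y)$ is parallel to it at distance $2a/|x-y|$. Write $|\cdot|_1$ for length measure on a line. The next theorem says that when $|A|/a$ is large, nearly every pair of points of $A$ is the base of a triangle of area $a$.

**Theorem 2.** *Let $A\subset\mathbb R^2$ be a Borel set of finite measure and let $a>0$. Then the set*
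$$
E_a(A)=\{(x,y)\in A\times A:\ x\ne y,\ |A\cap\ell_a(x,y)|_1=0\}
$$
*has four-dimensional Lebesgue measure at most $330\,a|A|$.*

The order $a|A|$ is optimal; see Section 5.

**Corollary 3.** *Let $d\ge2$, $a>0$ and $C_d=25\cdot2^{d-1}d!$. Every measurable $A\subset\mathbb R^d$ with $|A|>C_d\,a$ contains the vertices of a $d$-simplex of volume exactly $a$.*

All three results follow from one inequality. For a bounded Borel set $A$ and $(x,y)\in A\times A$, put
$$
Q_a(x,y)=\frac{|A\cap\ell_a(x,y)|_1}{|A\cap\ell_0(x,y)|_1}.
$$
The denominator is positive for almost every such pair, as we check in Section 2. We use the convention $0^{1+i\tau}=0$.

**Theorem 4 (high-low inequality).** *For every bounded Borel set $A\subset\mathbb R^2$, every $a>0$ and every $\tau\in\mathbb R$,*
$$
\left|\iint_{A\times A}Q_a(x,y)^{1+i\tau}\,dx\,dy-|A|^2\right|\le 99\,(1+\tau^2)\,a\,|A|.
$$

Only the case $\tau=0$ is needed for Theorem 1.

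### The method

The strategy comes from the work of Cohen, Pohoata and Zakharov [3] on Heilbronn's problem. They recast Roth's method [12] in terms of the high-low method of Guth, Solomon and Wang [8]. One counts incidences between a set and the lines spanned by its pairs. An initial estimate shows that a normalized count is large at a coarse scale, and $L^2$ orthogonality shows that it changes little as the scale is refined.

Here is the motivation for applying this to Erdős's question. Rescale $A$ into the unit square, so that $a$ becomes small. For perfectly spread lines, the error in [3, Theorem 3.1] at scale $\delta$ is of order $(\delta/|A|)^{1/2}$. Passing from $\ell_0$ to $\ell_a$ moves a typical line by about $a$. The error at that scale is small when $|A|/a$ is large, which is Erdős's condition.

For an arbitrary set the lines need not be well spread, and we cannot afford to lose even a logarithm by pigeonholing. Three devices deal with this.

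1. We divide by $|A\cap\ell_0(x,y)|_1$. The initial estimate then becomes the identity $\iint Q_0=|A|^2$.
2. After this division, the Fourier transform of the distribution of differences on a line is a *Lipschitz* function of two modulated Radon transforms of $1_A$.
3. We express orthogonality through a family of seminorms that are controlled under Lipschitz maps. This removes the need for any non-concentration hypothesis.

The third device uses the classical contraction principle for Dirichlet forms, due to Beurling and Deny. The weighted Cauchy–Schwarz step in Proposition 7 is modelled on the proof of the Carlson–Beurling inequality. The proofs below are self-contained apart from standard real and Fourier analysis.

## 2. A Fourier formula for the error

Sections 2–4 prove Theorem 4. Dilating the plane by a factor $\rho$ multiplies $a$ and $|A|$ by $\rho^2$, and multiplies both sides of the inequality by $\rho^4$. We may therefore assume that $a=1/2$. Fix a bounded Borel set $A$, and put $f=1_A$ and $\zeta=1+i\tau$.

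Our Fourier transform on $\mathbb R^d$ is $\widehat\varphi(\xi)=\int\varphi(x)e^{-ix\cdot\xi}dx$, so $\|\widehat\varphi\|_2^2=(2\pi)^d\|\varphi\|_2^2$. For a function of several variables, one of which is $s$, a tilde denotes the Fourier transform in $s$ alone, with dual variable $\lambda$. Integrals in $\theta$ are over $[0,\pi)$. Other one-dimensional integrals are over $\mathbb R$ unless indicated.

Let $e_\theta=(\cos\theta,\sin\theta)$ and $n_\theta=(-\sin\theta,\cos\theta)$, and put $f_\theta(u,s)=f(ue_\theta+sn_\theta)$. Define
$$
g_\theta(s)=\int f_\theta(u,s)\,du,\qquad
G_\theta(k,s)=\int f_\theta(u,s)e^{-iku}\,du,
$$
$$
D_\theta(r,s)=\int f_\theta(u,s)f_\theta(u+r,s)\,du.
$$
The function $D_\theta$ is even in $r$, and
$$
0\le D_\theta(r,s)\le g_\theta(s),\qquad |G_\theta(k,s)|\le g_\theta(s). \tag{1}
$$
Fubini's theorem gives
$$
\int D_\theta(r,s)e^{-ikr}\,dr=|G_\theta(k,s)|^2,\qquad
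\widetilde G_\theta(k,\lambda)=\widehat f(ke_\theta+\lambda n_\theta). \tag{2}
$$

Next define
$$
\gamma_\theta(s)=g_\theta(s)^{\zeta},\qquad
c_\theta(r,s)=\frac{D_\theta(r,s)}{g_\theta(s)^{\zeta}},\qquad
P_\theta(k,s)=\frac{|G_\theta(k,s)|^2}{g_\theta(s)^{\zeta}},
$$
with all three equal to 0 where $g_\theta(s)=0$. By (1), $\gamma_\theta$ and $c_\theta$ are bounded and have bounded support, uniformly in $\theta$. By (2),
$$
\int \widetilde c_\theta(r,\lambda)e^{-ikr}\,dr=\widetilde P_\theta(k,\lambda). \tag{3}
$$

Parametrize pairs of distinct points by
$$
x=ue_\theta+sn_\theta,\qquad y=x+re_\theta,\qquad r\in\mathbb R\setminus\{0\}.
$$
Polar coordinates for $y-x$ give $dx\,dy=|r|\,du\,ds\,dr\,d\theta$. Since $\det(y-x,z-x)=r(z\cdot n_\theta-s)$, we have
$$
|A\cap\ell_0(x,y)|_1=g_\theta(s),\qquad |A\cap\ell_{1/2}(x,y)|_1=g_\theta(s+1/r).
$$
By (1), $D_\theta(r,s)=0$ whenever $g_\theta(s)=0$. So the pairs in $A\times A$ with $g_\theta(s)=0$ form a null set, and $Q_{1/2}$ is defined almost everywhere. Integrating in $u$ gives
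$$
\iint_{A\times A}Q_{1/2}^{\zeta}=\iiint |r|\,c_\theta(r,s)\,\gamma_\theta(s+1/r)\,ds\,dr\,d\theta,
$$
$$
|A|^2=\iiint |r|\,c_\theta(r,s)\,\gamma_\theta(s)\,ds\,dr\,d\theta .
$$
Both integrals converge absolutely. Because $c_\theta$ is even in $r$, the first is unchanged when $s+1/r$ is replaced by $s-1/r$. Hence
$$
|A|^2-\iint_{A\times A}Q_{1/2}^{\zeta}
=\iiint |r|\,c_\theta(r,s)\left[\gamma_\theta(s)-\frac{\gamma_\theta(s+1/r)+\gamma_\theta(s-1/r)}2\right]ds\,dr\,d\theta .
$$
The Fourier transform in $s$ of the bracket is $(1-\cos(\lambda/r))\widehat\gamma_\theta(\lambda)$. Put
$$
w(t)=|t|\big(1-\cos(1/t)\big),\qquad w(0)=0.
$$
For a Borel function $v$ with $|v(t)|\le2|t|$, define
$$
\mathcal L(v)=\frac1{2\pi}\iiint|\lambda|\,v(r/\lambda)\,\widetilde c_\theta(r,-\lambda)\,\widehat\gamma_\theta(\lambda)\,dr\,d\lambda\,d\theta. \tag{4}
$$
Plancherel's theorem in $s$ now gives
$$
|A|^2-\iint_{A\times A}Q_{1/2}^{\zeta}=\mathcal L(w). \tag{5}
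$$

The integrand in (4) is dominated by
$$
2|r|\,|\widetilde c_\theta(r,-\lambda)|\,|\widehat\gamma_\theta(\lambda)|. \tag{6}
$$
This function is integrable. Indeed, it vanishes for $|r|>\operatorname{diam}A$, and its integral in $\lambda$ is at most $4\pi|r|\,\|c_\theta(r,\cdot)\|_2\|\gamma_\theta\|_2$, which is bounded. The diameter of $A$ is used only to justify convergence and does not enter any later estimate.

## 3. Orthogonality

Let $b>0$. For a measurable function $F=F_\theta(k,s)$ that is square integrable in $s$, define the seminorm
$$
N_b(F)=\left(\iiint\frac{b\lambda^2}{b^2+k^2\lambda^2}\,|\widetilde F_\theta(k,\lambda)|^2\,d\lambda\,dk\,d\theta\right)^{1/2}.
$$
If $F$ does not depend on $k$, as is the case for $g$ and $\gamma$, then integrating in $k$ gives
$$
N_b(F)^2=\pi\iint|\lambda|\,|\widehat F_\theta(\lambda)|^2\,d\lambda\,d\theta. \tag{7}
$$

**Lemma 5.** *For every $b>0$, we have $N_b(g)^2=4\pi^3|A|$ and $N_b(G)^2\le4\pi^3|A|$.*

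*Proof.* We have $\widehat g_\theta(\lambda)=\widehat f(\lambda n_\theta)$. So (7) and polar coordinates give
$$
N_b(g)^2=\pi\|\widehat f\|_2^2=4\pi^3|A|.
$$

For $G$, use (2) and, for each fixed $\theta$, substitute $\xi=ke_\theta+\lambda n_\theta$. This gives
$$
N_b(G)^2=\int_{\mathbb R^2}|\widehat f(\xi)|^2\int_0^\pi\frac{b\,(\xi\cdot n_\theta)^2}{b^2+(\xi\cdot e_\theta)^2(\xi\cdot n_\theta)^2}\,d\theta\,d\xi .
$$
Write $\rho=|\xi|>0$. The inner integrand is $\pi$-periodic in $\theta$, so the inner integral equals
$$
\int_0^\pi\frac{b\rho^2\sin^2\phi}{b^2+\rho^4\cos^2\phi\,\sin^2\phi}\,d\phi .
$$
Replace $b^2$ in the denominator by the smaller quantity $b^2\sin^4\phi$, and then substitute $t=\rho^2\cot\phi$. The integral is at most
$$
\int_0^\pi\frac{b\rho^2\csc^2\phi}{b^2+\rho^4\cot^2\phi}\,d\phi=\int\frac{b\,dt}{b^2+t^2}=\pi .
$$
Thus $N_b(G)^2\le\pi\|\widehat f\|_2^2=4\pi^3|A|$. ∎

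The next lemma transfers these linear estimates to the nonlinear expressions $P$ and $\gamma$.

**Lemma 6.** *For every $b>0$,*
$$
N_b(\gamma)\le|\zeta|\,(4\pi^3|A|)^{1/2},\qquad N_b(P)\le3|\zeta|\,(4\pi^3|A|)^{1/2}.
$$

*Proof.* For $\beta>0$ we have $\frac\beta2\int e^{-\beta|h|}\cos(\lambda h)\,dh=\beta^2/(\beta^2+\lambda^2)$. Therefore
$$
\frac{\lambda^2}{\beta^2+\lambda^2}=\frac\beta4\int|e^{i\lambda h}-1|^2e^{-\beta|h|}\,dh .
$$
Apply this with $\beta=b/|k|$, for $k\neq0$, and use Plancherel's theorem in $s$. Writing $\Delta_hF_\theta(k,s)=F_\theta(k,s+h)-F_\theta(k,s)$, we obtain
$$
N_b(F)^2=\frac{\pi b^2}{2}\iiiint\frac{e^{-b|h|/|k|}}{|k|^3}\,|\Delta_hF_\theta(k,s)|^2\,ds\,dh\,dk\,d\theta. \tag{8}
$$
So $N_b(F)$ is the $L^2$ norm of the differences $\Delta_hF$ with respect to a positive measure.

The map $q\mapsto q^\zeta$ is continuous on $[0,\infty)$, and its derivative has modulus $|\zeta|$ for $q>0$. Hence
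$$
|\Delta_h\gamma|\le|\zeta|\,|\Delta_hg|.
$$

Now consider $\Psi(p,q)=p^2q^{-\zeta}$ on the convex cone $\{0\le p\le q\}$, with $\Psi(0,0)=0$. It is continuous, and away from the origin
$$
|\partial_p\Psi|=\frac{2p}{q}\le2,\qquad |\partial_q\Psi|=|\zeta|\frac{p^2}{q^2}\le|\zeta| .
$$
By (1), the point $(|G|,g)$ always lies in this cone, and $P=\Psi(|G|,g)$. Integrating along a segment in the cone gives
$$
|\Delta_hP|\le2|\Delta_hG|+|\zeta|\,|\Delta_hg| .
$$

By (8) and the triangle inequality,
$$
N_b(\gamma)\le|\zeta|N_b(g),\qquad N_b(P)\le2N_b(G)+|\zeta|N_b(g).
$$
The result follows from Lemma 5 and $|\zeta|\ge1$. ∎

**Proposition 7.** *Let $v$ be a locally absolutely continuous function with $v,v'\in L^2(\mathbb R)$ and $|v(t)|\le2|t|$. Then*
$$
|\mathcal L(v)|\le6\pi\,|\zeta|^2\,|A|\,\big(\|v\|_2\|v'\|_2\big)^{1/2}.
$$

*Proof.* We may assume $v\ne0$. Put $b=\|v'\|_2/\|v\|_2>0$ and $m(\kappa)=\widehat v(-\kappa)/(2\pi)$. By Plancherel's theorem,
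$$
\int\frac{b^2+\kappa^2}{b}\,|m(\kappa)|^2\,d\kappa=\frac{b\|v\|_2^2+b^{-1}\|v'\|_2^2}{2\pi}=\frac{\|v\|_2\|v'\|_2}{\pi}. \tag{9}
$$
In particular $m\in L^1$, and $v(t)=\int m(\kappa)e^{-i\kappa t}d\kappa$ for all $t$.

Fix $\theta$ and $\lambda\ne0$. By Fubini's theorem, (3), and the substitution $\kappa=k\lambda$,
$$
\int v(r/\lambda)\,\widetilde c_\theta(r,-\lambda)\,dr
=\int m(\kappa)\widetilde P_\theta(\kappa/\lambda,-\lambda)\,d\kappa
=|\lambda|\int m(k\lambda)\widetilde P_\theta(k,-\lambda)\,dk .
$$
Inserting this in (4) gives
$$
|\mathcal L(v)|\le\frac1{2\pi}\iiint\lambda^2\,|m(k\lambda)|\,|\widetilde P_\theta(k,-\lambda)|\,|\widehat\gamma_\theta(\lambda)|\,dk\,d\lambda\,d\theta .
$$
The weight defining $N_b$ is even in $\lambda$. So the Cauchy–Schwarz inequality yields
$$
|\mathcal L(v)|\le\frac{N_b(P)}{2\pi}\left(\iiint\lambda^2\,\frac{b^2+k^2\lambda^2}{b}\,|m(k\lambda)|^2\,|\widehat\gamma_\theta(\lambda)|^2\,dk\,d\lambda\,d\theta\right)^{1/2}.
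$$
Integrate in $k$ using (9), and then use (7). The triple integral equals
$$
\frac{\|v\|_2\|v'\|_2}{\pi}\iint|\lambda|\,|\widehat\gamma_\theta(\lambda)|^2\,d\lambda\,d\theta=\frac{\|v\|_2\|v'\|_2}{\pi^2}\,N_b(\gamma)^2 .
$$
Therefore
$$
|\mathcal L(v)|\le\frac{N_b(P)N_b(\gamma)}{2\pi^2}\big(\|v\|_2\|v'\|_2\big)^{1/2}.
$$
By Lemma 6, $N_b(P)N_b(\gamma)\le12\pi^3|\zeta|^2|A|$, which completes the proof. ∎

## 4. Summing the low and high frequencies

Proposition 7 does not apply to $w$ itself, because $w'\notin L^2$. We cut $w$ at some of its zeros. Put $u_0=0$ and $u_j=2\pi\cdot9^{j-1}$ for $j\ge1$. For $j\ge0$ define
$$
w_j(t)=\begin{cases}w(t)&\text{if }t\neq0\text{ and }u_j\le1/|t|<u_{j+1},\\0&\text{otherwise.}\end{cases}
$$
Then $w_j\ge0$ and $w=\sum_{j\ge0}w_j$. Each $w_j$ is continuous and piecewise smooth, since $w(t)=0$ when $1/|t|$ is a multiple of $2\pi$.

In (4), the piece $w_0$ selects the low frequencies $|\lambda|<2\pi|r|$, whose wavelength exceeds the shift $1/|r|$. The pieces $w_j$ with $j\ge1$ select successively higher frequencies.

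**Lemma 8.** $\displaystyle\sum_{j\ge0}\big(\|w_j\|_2\|w_j'\|_2\big)^{1/2}<2.62$.

*Proof.* For $t>0$ and $u=1/t$ we have $w'(t)=1-\cos u-u\sin u$. Hence
$$
\|w_j\|_2^2=2\int_{u_j}^{u_{j+1}}\frac{(1-\cos u)^2}{u^4}\,du,\qquad
\|w_j'\|_2^2=2\int_{u_j}^{u_{j+1}}\Big(\frac{1-\cos u}{u}-\sin u\Big)^2du .
$$
The last integrand equals
$$
\sin^2u-\frac{d}{du}\,\frac{(1-\cos u)^2}{u}.
$$
The function $(1-\cos u)^2/u$ vanishes at every $u_j$ (as a limit when $j=0$). Thus
$$
\|w_j'\|_2^2=u_{j+1}-u_j. \tag{10}
$$

*The term $j=0$.* Using a classical integral,
$$
\|w_0\|_2^2\le2\int_0^\infty\frac{(1-\cos u)^2}{u^4}\,du=\int_0^\infty\frac{\sin^4t}{t^4}\,dt=\frac\pi3 .
$$
By (10), this term of the sum is at most $(2\pi^2/3)^{1/4}<1.61$.

*The terms $j\ge1$.* Let $\Phi(u)=2(1-\cos u)-\frac14\sin^2u$. Then $\Phi\ge0$, both $\Phi$ and $\Phi'$ vanish on $2\pi\mathbb Z$, and $(1-\cos u)^2=\frac32-\Phi''(u)$. Integrating by parts twice,
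$$
\|w_j\|_2^2=3\int_{u_j}^{u_{j+1}}\frac{du}{u^4}-40\int_{u_j}^{u_{j+1}}\frac{\Phi(u)}{u^6}\,du\le u_j^{-3}.
$$
By (10), $\|w_j'\|_2^2=8u_j$. So these terms contribute at most
$$
\sum_{j\ge1}8^{1/4}u_j^{-1/2}=\frac32\cdot\frac{8^{1/4}}{\sqrt{2\pi}}<1.01 .
$$
Adding the two bounds proves the lemma. ∎

**Proof of Theorem 4.** Dominated convergence, with the majorant (6), gives $\mathcal L(w)=\sum_j\mathcal L(w_j)$. By (5), Proposition 7 and Lemma 8,
$$
\left||A|^2-\iint_{A\times A}Q_{1/2}^{\zeta}\right|\le6\pi\cdot2.62\,|\zeta|^2|A|\le\frac{99}{2}(1+\tau^2)|A| .
$$
This is the required inequality for $a=1/2$. The general case follows by dilation, as noted in Section 2. ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** By inner regularity, we may replace $A$ by a compact subset of measure greater than $99a$. Theorem 4 with $\tau=0$ gives
$$
\iint_{A\times A}Q_a\ge|A|\,\big(|A|-99a\big)>0 .
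$$
So there are distinct $x,y\in A$ with $|A\cap\ell_a(x,y)|_1>0$. For any $z\in A\cap\ell_a(x,y)$, the triangle $xyz$ has area exactly $a$. ∎

**Proof of Theorem 2.** Suppose first that $A$ is bounded. Define $\chi(q)=\exp(-\frac12\log^2q)$ for $q>0$, and $\chi(0)=0$. Then $0\le\chi\le1$ and $\chi(1)=1$.

Let $\sigma$ be the standard Gaussian probability measure on $\mathbb R$. For $q>0$,
$$
\sqrt e\int e^{i\tau}q^{1+i\tau}\,d\sigma(\tau)=\sqrt e\;q\,\exp\big(-\tfrac12(1+\log q)^2\big)=\chi(q).
$$
The two outer expressions also agree at $q=0$. Since $Q_a$ is integrable on $A\times A$, Fubini's theorem gives
$$
\iint_{A\times A}\big(1-\chi(Q_a)\big)=\sqrt e\int e^{i\tau}\left(|A|^2-\iint_{A\times A}Q_a^{1+i\tau}\right)d\sigma(\tau).
$$
The integrand on the left is nonnegative, and it equals 1 almost everywhere on $E_a(A)$. By Theorem 4,
$$
|E_a(A)|\le99\sqrt e\;a|A|\int(1+\tau^2)\,d\sigma(\tau)=198\sqrt e\;a|A|\le330\,a|A| .
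$$

For unbounded $A$, let $B_R$ be the disc of radius $R$ about the origin. Then $E_a(A)\cap(B_R\times B_R)\subset E_a(A\cap B_R)$. Apply the bounded case and let $R\to\infty$. ∎

**Sharpness of Theorem 2.** Fix an integer $N\ge1$. For large $L$, let $A_L$ be the union of $N$ disjoint discs of area $a$, centred at $(L,0),(2L,0),\dots,(NL,0)$.

Take $x,y$ in the same disc, in fixed positions relative to its centre, with $y-x$ not horizontal. The line $\ell_a(x,y)$ misses that disc, because a disc of area $a$ contains no triangle of area $a$. Since the line is not horizontal, it also misses the other discs once $L$ is large. By Fatou's lemma,
$$
\liminf_{L\to\infty}|E_a(A_L)|\ge Na^2=a|A_L| .
$$
So the constant 330 cannot be replaced by any number smaller than 1, however large $|A|/a$ is.

**Proof of Corollary 3.** We have $C_2=100$ and $C_d=2d\,C_{d-1}$. The case $d=2$ follows from Theorem 1. Let $d\ge3$ and assume the result in dimension $d-1$.

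By inner regularity we may assume that $A$ is compact. Let $W>0$ be the difference between the largest and smallest values of the last coordinate on $A$. By Fubini's theorem, some horizontal hyperplane $H$ meets $A$ in a set of $(d-1)$-dimensional measure greater than $C_da/W$. Some point $z\in A$ lies at distance $h\ge W/2$ from $H$, and
$$
\frac{C_d\,a}{W}=C_{d-1}\frac{2da}{W}\ge C_{d-1}\frac{da}{h}.
$$
By induction, $A\cap H$ contains the vertices of a $(d-1)$-simplex of volume $da/h$. Together with $z$, they span a $d$-simplex of volume $a$. ∎
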